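\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{Sharp Fluctuations for\\ Rotor-Router Aggregation on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how far the rotor-router cluster on $\Z^d$, $d\geq 2$, is from the Euclidean
ball of the same volume. For independent uniform initial rotors and a centrally symmetric
rotor sequence, such as the clockwise one on $\Z^2$, the error at radius $r$ is almost surely
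of exact order $\log\log r$. We also construct, for every rotor sequence, an initial
configuration with error of order $\log r$. Thus the logarithmic bound of Levine and Peres
is optimal in the worst case, while the typical fluctuations are exponentially smaller but
still unbounded.
\end{abstract}
\begin{center}
{\small\textbf{Keywords:} growth model, rotor-router, fluctuations, odometer, homogenization.}
\end{center}

\section{Introduction}

In a \emph{rotor-router walk}, every vertex of a graph sends the particles which visit it to
its neighbours in a fixed cyclic order. The model goes back to \textsc{Priezzhev, Dhar, Dhar
and Krishnamurthy} \cite{PDDK}. On $\Z^d$ we describe the cyclic order at $x$ (the
\emph{rotor sequence}) together with its starting point (the \emph{initial rotor}) by an ordering
\[
\omega_x=\big(\omega_x(1),\dots,\omega_x(2d)\big)
\]
of the directions $\pm e_1,\dots,\pm e_d$, extended periodically. The $j$-th departure from $x$
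leads to $x+\omega_x(j)$. We call $\omega=(\omega_x)_{x\in\Z^d}$ a \emph{rotor configuration}.
Changing the initial rotor at $x$ amounts to a cyclic shift of $\omega_x$.

\emph{Rotor-router aggregation}, proposed by Propp, is the following growth model. Put
$R_1=\{o\}$, where $o$ is the origin. To obtain $R_{n+1}$, let a particle walk from $o$ until it
leaves $R_n$, and add its final position to $R_n$. The rotors are never reset. Let $\beta$ be
the volume of the unit ball, let $r=(n/\beta)^{1/d}$, and write $B_\rho$ for the open Euclidean
ball of radius $\rho$ around $o$. The subject of this paper is the \emph{fluctuation}
\[
\delta_n=\inf\big\{\delta>0:\ B_{r-\delta}\cap\Z^d\subset R_n\subset B_{r+\delta}\big\}.
\]

On some graphs the cluster can be computed exactly for suitable initial rotors, and there are
no fluctuations. This was done by \textsc{Landau and Levine} \cite{LL} on regular trees, by
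\textsc{Kager and Levine} \cite{KL} on the layered square lattice, and by \textsc{Huss and Sava}
\cite{HS} on the comb. On $\Z^d$, \textsc{Levine and Peres} proved a logarithmic inner and a
polynomial outer bound in \cite{LP09}. In \cite{LP17} they obtained $\delta_n=O(\log r)$ for all
rotor configurations, and asked whether the fluctuations are bounded. \textsc{Doerr and
Friedrich} \cite[Section 8]{DF}, whose simulations include random initial rotors, name the
conjectured constant bound as the main open problem. Much larger simulations are due to
\textsc{Friedrich and Levine} \cite{FL}. For internal diffusion limited aggregation, where the
particles are random walks, the fluctuations are $O(\log r)$ for $d=2$ and $O(\sqrt{\log r})$ for
$d\geq3$; see \textsc{Jerison, Levine and Sheffield} \cite{JLS} and \textsc{Asselah and
Gaudilli\`ere} \cite{AG}. For a single walker among independent uniform rotors on $\Z^2$, a shape
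theorem was recently proved by \textsc{Bou-Rabee and Peres} \cite{BP}.

Our main result gives the order of $\delta_n$ for random rotors.

\begin{thm}\label{thm:random}
Let $d\geq2$, and let the orderings $\omega_x$ be independent with common law $\mu$.
There are constants $c,C>0$, depending only on $d$, such that the following holds almost surely.
\begin{enumerate}[\upshape(a)]
\item If $-\omega_x$ has the same law as $\omega_x$, then $\delta_n\leq C\log\log r$ for all large $n$.
\item If $\mu$ gives positive mass to all cyclic shifts of some ordering, then
$\delta_n\geq c\log\log r$ for all large $n$.
\end{enumerate}
In particular, for independent uniform initial rotors, with the clockwise rotor sequence on $\Z^2$
or the sequence $(e_1,\dots,e_d,-e_1,\dots,-e_d)$ on $\Z^d$, almost surely
\[
c\log\log r\leq\delta_n\leq C\log\log r\qquad\text{for all large }n.
\]
\end{thm}

The second result shows that the bound of Levine and Peres cannot be improved without an
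assumption on the initial rotors.

\begin{thm}\label{thm:worst}
Let $d\geq2$, and fix any rotor sequence, the same at all vertices. There is a choice of initial
rotors such that $\delta_n\geq c\log r$ for all large $n$, where $c=c(d)>0$.
\end{thm}

The paper is organized as follows. In Section \ref{sec:prelim} we express the displacement of the
boundary as a singular integral of the rounding errors made by the rotors. Every dyadic scale
contributes $O(1)$ to this integral, which accounts for the bound $\log r$. To do better one
needs a large-scale Lipschitz estimate, of the kind known in homogenization from
\textsc{Avellaneda and Lin} \cite{AL} and \textsc{Armstrong and Smart} \cite{AS}. Their results
rely on uniform ellipticity, which the rotor-router equation does not have. Our substitute is
proved in Section \ref{sec:mono}: by concentration of measure, solutions belonging to two
\emph{different} typical rotor configurations satisfy almost the same monotonicity inequality as
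solutions belonging to the same one. In Section \ref{sec:large} we treat the scales above
$\sqrt r$ by comparing the odometer function with its own point reflections. In Section
\ref{sec:small} we treat the scales below $\sqrt r$ by comparing it with solutions for periodic
rotors, in an iteration of De Giorgi type with $O(\log\log r)$ steps. Section \ref{sec:lower}
contains both lower bounds. It uses the rotor weights of \textsc{Holroyd and Propp} \cite{HP},
which also served in \cite{HS} to compute harmonic measures.

We do not know whether the symmetry assumption in Theorem \ref{thm:random}(a) is necessary. The
theorems make no statement about the configuration in which all rotors start in the same
direction, nor about the non-periodic random stacks simulated in \cite{FL}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n$ is large and
\[
L=(\log r)^3 .
\]
The constants $c,C>0$ and those in $O(\cdot)$ and $\asymp$ depend only on $d$. We write $B(x,\rho)$
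for Euclidean balls; sums and cardinalities refer to lattice points. The \emph{depth} of $x$ is
$t_x=r-|x|$. Ordinary derivatives are denoted by $\partial$. The discrete operators are
\[
\nabla_if(x)=f(x+e_i)-f(x),\qquad \dv J(x)=\sum_i\big(J_i(x)-J_i(x-e_i)\big),\qquad \Delta=\dv\nabla .
\]
Our starting point is the following result of \cite{LP17}, in which the rotor sequence may depend
on the vertex.

\begin{thm}[Levine, Peres]\label{thm:LP}
For every rotor configuration, $\delta_n\leq C\log r$.
\end{thm}

\subsection{Currents}

Let $\D=\frac1{2d}\Z$. If $\omega_x(j)=e$ with $1\leq j\leq 2d$, put
$N_{x,e}(s)=\lfloor s+1-j/(2d)\rfloor$ for $s\in\D$. For $s\geq0$ this is the number of steps in
direction $e$ among the first $2ds$ departures from $x$. The function $N_{x,e}$ is
non-decreasing, and
\[
N_{x,e}(s+1)=N_{x,e}(s)+1,\qquad N_{x,e}(0)=0,\qquad \sum_eN_{x,e}(s)=2ds .
\]
The \emph{current} of a $\D$-valued function $f$ is the integer vector field
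\[
J_i(x)=N_{x+e_i,-e_i}\big(f(x+e_i)\big)-N_{x,e_i}\big(f(x)\big).
\]
As in \cite{LP09}, we split it as
\begin{equation}\label{eq:theta}
J=\nabla f+\theta,\qquad |\theta_i|\leq2 .
\end{equation}
The error $\theta$ vanishes on every edge at both ends of which $f$ is an integer.

The \emph{odometer function} $u(x)$ counts the departures from $x$ during the growth of $R_n$.
Put $v=u/(2d)$, which vanishes outside $R_n$. Unless stated otherwise, $J$ and $\theta$ belong to
$v$. Since $\dv J(x)$ is the net number of particles received by $x$,
\begin{equation}\label{eq:main}
\Delta v+\dv\theta=\dv J=\one_{R_n}-n\one_{\{o\}} .
\end{equation}

\subsection{Linear estimates}

Let $\Gamma(x)=\frac1{2\pi}\log|x|$ for $d=2$, and $\Gamma(x)=-|x|^{2-d}/(d(d-2)\beta)$ for
$d\geq3$. We write $\Gamma(\rho)$ for its value at $|x|=\rho$. There is a function $g$ on $\Z^d$,
invariant under the lattice symmetries fixing $o$, with $\Delta g=\one_{\{o\}}$ and
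$g(x)=\Gamma(x)+O(|x|^{-d})$; see \cite[Section 2]{LP17} and the references there. By
\eqref{eq:main},
\begin{equation}\label{eq:rep}
v(x)=\sum_{y\in R_n}g(x-y)-ng(x)+\sum_y\nabla_y\big[g(x-y)\big]\cdot\theta(y).
\end{equation}

\begin{lem}\label{lem:linear}
Let $\theta$ be any vector field with $|\theta_i|\leq2$.
\begin{enumerate}[\upshape(a)]
\item For each $s\geq1$ there is a function $\psi$ with $|\psi|\leq Cs$ and
$|\Delta\psi-\dv\theta|\leq C/s$. It has every period that $\theta$ has.
\item If $\rho\geq2$ and $\Delta f=F+\dv\theta$ on $B(x,\rho)$, then, with maxima over $B(x,\rho+1)$,
\[
|\nabla f(x)|\leq C\big(\rho^{-1}\max|f|+\rho\max|F|+\max|\theta|\,\log\rho\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The kernel of $\e^{t\Delta}$ is a product of one-dimensional unimodal probability kernels
bounded by $Ct^{-1/2}$. Hence $|\e^{t\Delta}\dv\theta|\leq Ct^{-1/2}$, and we take
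$\psi=-\int_0^{s^2}\e^{t\Delta}\dv\theta\,dt$.

(b) Set $F$ and $\theta$ to zero outside $B(x,\rho+1)$, and let $f_1=(g-\Gamma(\rho))*(F+\dv\theta)$.
First and second differences of $g$ are $O(|y|^{1-d})$ and $O(|y|^{-d})$. So
$|f_1|\leq C(\rho^2\max|F|+\rho\max|\theta|)$ on the ball, and $\nabla f_1(x)$ satisfies the claimed
bound. The harmonic function $f_2=f-f_1$ satisfies $|\nabla f_2(x)|\leq C\rho^{-1}\max|f_2|$, by
\cite[Theorem 1.7.1]{La}.
\end{proof}

Since $\Delta\Gamma(x)=O(|x|^{-d-2})$, part (b) with $\theta=0$ also gives
\begin{equation}\label{eq:fine}
\nabla(g-\Gamma)(x)=O(|x|^{-d-1}).
\end{equation}

\subsection{The displacement of the boundary}

The continuous counterpart of $v$ for a ball of radius $\rho$ is
$\varphi_\rho^+=\varphi_\rho\one_{B_\rho}$, where
\[
\varphi_\rho(x)=\frac{|x|^2-\rho^2}{2d}+\beta\rho^d\big(\Gamma(\rho)-\Gamma(x)\big).
\]
The function $\varphi_\rho$ and its gradient vanish on $|x|=\rho$. With $\hat x=x/|x|$, its Hessian is
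\begin{equation}\label{eq:hess}
\partial^2\varphi_\rho(x)=\frac1dI-\frac1d\Big(\frac\rho{|x|}\Big)^d\big(I-d\,\hat x\hat x^{T}\big).
\end{equation}
This matrix has trace $1$, and equals $\hat x\hat x^T$ on the sphere. Consequently
$\Delta\varphi_\rho=1+O(\rho^{-2})$ and $\Delta\varphi^+_\rho\leq1+C/\rho$ for $|x|\geq\rho/2$. Moreover,
\begin{equation}\label{eq:shift}
\varphi_\rho(x)\asymp(\rho-|x|)^2,\qquad \frac{\partial}{\partial\rho}\varphi_\rho(x)\asymp\rho-|x|
\qquad\text{for }\rho/2\leq|x|\leq\rho .
\end{equation}
Write $\varphi=\varphi_r$, and define
\[
w=v-\varphi^+,\qquad a(x)=\frac{w(x)}{t_x}\quad\text{for }L\leq t_x\leq4\sqrt r .
\]
By \eqref{eq:shift}, one may think of $a(x)$ as the displacement of the boundary as seen from $x$.
The next lemma reduces Theorem \ref{thm:random}(a) to a bound on $a$ at polylogarithmic depth.

\begin{lem}\label{lem:reduce}
Let $2L\leq t\leq\sqrt r$ and $1\leq A\leq\log r$. If $|a(x)|\leq A$ whenever $t/2\leq t_x\leq2t$,
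then $\delta_n\leq C(A+\log t)$.
\end{lem}

\begin{proof}
Put $S_\rho=\{x\in\Z^d:\rho-1<|x|\leq\rho\}$. Let $\rho=r+O(\log r)$ and $s_0\leq s\leq t$, where
$s_0$ is a large constant. With $\psi$ from Lemma \ref{lem:linear}(a), we have
$\Delta(v+\psi)=\one_{R_n}+O(1/s)$ away from $o$.

\textbf{Outer bound.} Suppose that $v\leq\varphi_\rho$ on $S_{\rho-s}$. The function
$v+\psi-(1-C/s)\varphi^+_\rho$ is subharmonic on the finite set $R_n\cap\{|x|>\rho-s\}$. It is at most
$Cs$ on the outer boundary of this set, whose points lie in $S_{\rho-s}$ or have $v=0$. Therefore
\[
v\leq\varphi_\rho^++Cs\qquad\text{on }\{|x|>\rho-s\}.
\]
By \eqref{eq:shift}, our supposition now holds for $(\rho+C,s/2)$ in place of $(\rho,s)$. It holds
initially for $(r+CA,t)$. After $O(\log t)$ repetitions we get $v\leq C$ outside a ball $B_\rho$
with $\rho\leq r+C(A+\log t)$.

We finish with a counting argument from \cite{LP17}. Let $x\in R_n$, and let $n_k$ be the number of
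points of $R_n$ in the cube of radius $k$ around $x$. Each particle which settles in this cube
enters it from one of $n_{k+1}-n_k$ vertices. So $n_k\leq C(n_{k+1}-n_k)$ as long as the cube of
radius $k+1$ avoids $B_\rho$. Since $1\leq n_k\leq(2k+1)^d$, such exponential growth lasts only for a
bounded number of steps. Thus $|x|\leq\rho+C$.

\textbf{Inner bound.} Suppose that $v\geq\varphi_\rho$ on $S_{\rho-s}$. Then
$v+\psi-(1+C/s)\varphi_\rho$ is superharmonic on $\{\rho-s<|x|<\rho\}$, and at least $-Cs$ on the outer
boundary. So $v\geq\varphi_\rho-Cs$ in this annulus. By \eqref{eq:shift}, with $\rho'=\rho-C$,
\[
v\geq\varphi_{\rho'}>0\qquad\text{on }\{\rho-s<|x|\leq\rho'-s/2\}.
\]
Starting from $(r-CA,t)$ and repeating, we find that $R_n$ contains all vertices with
$r-t\leq|x|\leq r-C(A+\log t)$. It contains those with $|x|<r-t$ by Theorem \ref{thm:LP}.
\end{proof}

We extend $\theta$ to $\R^d$ as a constant on the unit cube around each vertex. Let $R_n^\Box$ be the
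union of the unit cubes around the points of $R_n$.

\begin{lem}\label{lem:kernel}
We have $|\nabla w|\leq L$ on $\{r/2\leq|x|\leq2r\}$. For $L\leq t_x\leq4\sqrt r$,
\begin{equation}\label{eq:a}
a(x)=\int_{B_{2r}}K(x,y)\cdot\theta(y)\,dy+O(1),
\end{equation}
where the kernel satisfies $\int_{B(x,100t_x)}|K(x,y)|\,dy\leq C$ and, for $|x-y|\geq10t_x$,
\begin{equation}\label{eq:K}
|K|\leq C|x-y|^{-d},\qquad|\partial_xK|+|\partial_yK|\leq C|x-y|^{-d-1}.
\end{equation}
Finally, if $x,x'$ have depths in $[L,4\sqrt r]$ and $|x-x'|\leq4\sqrt r$, then
\begin{equation}\label{eq:osc}
|a(x)|\leq C\log r,\qquad|a(x)-a(x')|\leq C\log\Big(2+\frac{|x-x'|}{\min(t_x,t_{x'})}\Big).
\end{equation}
\end{lem}

\begin{proof}
The function $\sigma=\one_{R_n^\Box}-\one_{B_r}$ has integral zero. By Theorem \ref{thm:LP}, it is
supported within distance $C\log r$ of the sphere $|y|=r$. For $x\in\R^d$ define
\[
\tilde w(x)=\int\Gamma(x-y)\sigma(y)\,dy+\int\partial_y\big[\Gamma(x-y)\big]\cdot\theta(y)\,dy .
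\]
Newton's theorem gives $\varphi^+=\Gamma*\one_{B_r}-n\Gamma$. Replacing a summand in \eqref{eq:rep} by
the corresponding integral over a unit cube costs $O((1+|x-y|)^{-d})$. Hence $w=\tilde w+O(\log r)$
at all vertices with $r/3\leq|x|\leq3r$. The integral of $(1+|x-y|)^{1-d}$ over a sphere of radius at
most $2r$ is $O(\log r)$, and so is the integral of $(1+|x-y|)^{-d}$ over $B_{2r}$. Therefore
$|\tilde w(x)-\tilde w(x')|\leq C\log^2r$ for $|x-x'|\leq\sqrt d$. This proves the first claim.

Now let $L\leq t_x\leq4\sqrt r$ and $\bar x=r^2x/|x|^2$. Since $w=0$ near $\bar x$, we have
$\tilde w(\bar x)=O(\log^2r)$. Subtracting $(r/|x|)^{d-2}\tilde w(\bar x)$ from $\tilde w(x)$ gives
\[
w(x)=\int G(x,y)\sigma(y)\,dy+\int\partial_yG(x,y)\cdot\theta(y)\,dy+O(\log^2r),
\]
where $G(x,y)=\Gamma(x-y)-\Gamma\big(\tfrac{|x|}r(\bar x-y)\big)$. For $d=2$ we have used $\int\sigma=0$.
As $G$ vanishes for $|y|=r$, we have $|G|\leq C|x-y|^{1-d}\log r$ on the support of $\sigma$. So the
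first integral is $O(L)$, and \eqref{eq:a} holds with $K=\partial_yG/t_x$.

The bound on $B(x,100t_x)$ follows from $|\partial_yG|\leq C(|x-y|^{1-d}+|\bar x-y|^{1-d})$. For
\eqref{eq:K}, put $b=(r^2-|x|^2)(r^2-|y|^2)/r^2$. Then $\frac{|x|^2}{r^2}|\bar x-y|^2=|x-y|^2+b$, so
\[
\frac{G(x,y)}{t_x}=-\frac1{2d\beta}\cdot\frac b{t_x}\int_0^1\big(|x-y|^2+sb\big)^{-d/2}ds .
\]
If $|x-y|\geq10t_x$, the bracket is comparable to $|x-y|^2$. For $k\leq2$, its derivatives of order $k$
are $O(|x-y|^{2-k})$, and those of $b/t_x$ are $O(|x-y|^{1-k})$. This gives \eqref{eq:K}.

The kernel bounds imply $|a|\leq C\log r$. They also imply $|a(x)-a(x')|\leq C$ for
$|x-x'|\leq t_x/2$, if we split the integral at $|y-x|=20t_x$. For general $x,x'$, move inwards from
both points, increasing the depth geometrically until it is at least a constant multiple of
$|x-x'|$, and then cross in a bounded number of steps.
\end{proof}

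In particular $v\leq r^3$ on $\{|x|\geq r/2\}$.

\section{Approximate Monotonicity}\label{sec:mono}

In Sections \ref{sec:mono}--\ref{sec:small} we assume the hypothesis of Theorem \ref{thm:random}(a).

An \emph{$\ell$-cube} is a set $Q=x_0+\{0,\dots,\ell-1\}^d$ with $\ell\geq3$. It is a \emph{grid cube}
if $x_0\in\ell\Z^d$. A function $f:Q\to\D$ is a \emph{solution in $Q$}, for a given rotor
configuration, if its current has divergence $1$ at every vertex all of whose neighbours lie in $Q$.
Its \emph{boundary data} consist of two numbers for each remaining vertex $x\in Q$: the value $f(x)$,
and the net current $\iota(x)$ into $x$ along the edges inside $Q$. These notions involve only the
rotors in $Q$.

\begin{defn}
Boundary data on an $\ell$-cube $Q$ are \emph{likely} if, with probability at least
$\exp(-L\ell^{d-1})$, the random rotor configuration admits a solution in $Q$ with these data.
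A rotor configuration is \emph{typical} if, in every cube $Q\subset B_{2r}$, each of its solutions
with $|f|\leq r^3$ has likely boundary data.
\end{defn}

The property of being a solution with likely data, for some rotor configuration, is preserved by
three operations:
\begin{enumerate}[(i)]
\item translations;
\item adding $k\cdot x+k_0$ with $k\in\Z^d$ and $k_0\in\Z$, which adds $k$ to the current;
\item point reflections $f(x)\mapsto f(y-x)$ with $y\in\Z^d$, where $\omega_x$ is replaced by
$-\omega_{y-x}$. This leaves the law of $\omega$ unchanged.
\end{enumerate}

\begin{lem}\label{lem:typical}
Almost surely, $\omega$ is typical for all large $n$.
\end{lem}

\begin{proof}
Functions with $|f|\leq r^3$ on an $\ell$-cube have at most $\exp(C\ell^{d-1}\log r)$ different boundary
data. So the probability that $\omega$ realizes one of them which is not likely is at most
$\exp(-\ell^{d-1}(L-C\log r))\leq\e^{-L/2}$. There are $O(r^{d+1})$ cubes in $B_{2r}$, and
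$r^{d+1}\e^{-L/2}$ is summable in $n$.
\end{proof}

From now on, until Section \ref{sec:lower}, $\omega$ is a fixed typical configuration. The
following lemma is the main tool of the paper.

\begin{lem}\label{lem:mono}
Let $f,f'$ be $\D$-valued functions with currents $J,J'$, taken with respect to two possibly different
rotor configurations. Let $Z$ be either $\lceil f-f'\rceil$ or its positive part. Then
\begin{equation}\label{eq:edge}
(J_i-J_i')\,\nabla_iZ\geq|\nabla_iZ|-9
\end{equation}
everywhere. If $f$ and $f'$ are solutions with likely boundary data in an $\ell$-cube $Q$, then
\begin{equation}\label{eq:mono}
I_Q:=\sum_{x\in Q}(J-J')(x)\cdot\nabla Z(x)\geq-C\,(L/\ell)^{1/2}\,\ell^d .
\end{equation}
\end{lem}

\begin{proof}
Put $D=f-f'$. We have $\nabla_iZ\,\nabla_iD\geq0$ and $|\nabla_iD|\geq|\nabla_iZ|-1$. Also
$|J_i-J'_i-\nabla_iD|\leq4$ by \eqref{eq:theta}. So the left side of \eqref{eq:edge} is at least
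$|\nabla_iZ|^2-5|\nabla_iZ|\geq|\nabla_iZ|-9$.

If the two rotor configurations agree at $x$ and $y=x+e_i$, then even
\begin{equation}\label{eq:exact}
(J_i-J'_i)(x)\,\nabla_iZ(x)\geq0 .
\end{equation}
Indeed, suppose that $Z(y)>Z(x)$, and let $k=\lceil D(x)\rceil$. Then $f(x)\leq f'(x)+k$ and
$f(y)\geq f'(y)+k$. Since the functions $N$ are non-decreasing and $f'+k$ has current $J'$, we get
$J_i(x)\geq J_i'(x)$. The case $Z(y)<Z(x)$ is symmetric.

Let $I^\circ$ be the part of $I_Q$ which comes from edges inside $Q$. By \eqref{eq:edge},
$I_Q\geq I^\circ-C\ell^{d-1}$. Summation by parts gives
\[
I^\circ=-\sum_xZ(x)\big(\iota(x)-\iota'(x)\big),
\]
where $x$ runs over the boundary vertices of $Q$. So $I^\circ$ depends only on the two boundary data,
and we may compute it from any solutions which realize them.

Let $\mathcal A$ and $\mathcal A'$ be the sets of rotor configurations on $Q$ which realize the data
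of $f$ and of $f'$. Let $X$ be the Hamming distance from a random configuration to $\mathcal A$.
By the bounded differences inequality \cite{McD}, each of the events $\pm(X-\mathbb EX)\geq s$ has
probability at most $\exp(-2s^2/\ell^d)$. Both $\mathcal A$ and $\mathcal A'$ have probability at least
$\exp(-L\ell^{d-1})$. It follows that $\mathbb EX$ and $\min_{\mathcal A'}X-\mathbb EX$ are both at most
$(L\ell^{2d-1}/2)^{1/2}$. Thus some configuration in $\mathcal A$ differs from some configuration in
$\mathcal A'$ at no more than $(2L/\ell)^{1/2}\ell^d$ vertices. Compute $I^\circ$ from solutions for these
two configurations. Using \eqref{eq:edge} on the edges which touch a vertex of disagreement, and
\eqref{eq:exact} on all others, we obtain \eqref{eq:mono}.
\end{proof}

\section{Scales above \texorpdfstring{$\sqrt r$}{the square root of r}}\label{sec:large}

In this section we show that $\theta$ has a small average on most cubes of radius $\sqrt r$. Put
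$\eps=L^{-4}$, and write $[F](x)$ for the average of $F$ over the vertices $y$ with
$|y-x|_\infty\leq\sqrt r$.

\begin{defn}
A vertex $x$ is \emph{generic} if $2r/3\leq|x|\leq r-10d\sqrt r$ and the set
\[
\big\{\partial^2\varphi(x)\,y+k:\ y,k\in\Z^d,\ |y|_\infty\leq\eps^2\sqrt r\big\}
\]
is $\eps$-dense in $\R^d$.
\end{defn}

The next proof is a quantitative form of two standard arguments for monotone operators, Minty's
device and the div-curl lemma of Murat and Tartar; see \cite{Ta}.

\begin{lem}\label{lem:average}
If $x_0$ is generic, then $|[\theta](x_0)|\leq C/L$.
\end{lem}

\begin{proof}
Let $M=\partial^2\varphi(x_0)$. We move the origin of coordinates to $x_0$ and work in
$\{|x|_\infty\leq2\sqrt r\}$, where $\dv J=1$. Let $q$ be the second order Taylor polynomial of $\varphi$
at $x_0$, with linear part $b\cdot x$. Write
\[
v=q+h,\qquad J=\nabla q+j .
\]
Then $\dv j=0$ and $j-\nabla h=\theta$. The third derivatives of $\varphi$ are $O(1/r)$, so Lemma
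\ref{lem:kernel} gives $|\nabla h|,|j|\leq CL$.

Let $\av F=\av F(\xi)$ be the average of $F$ over $\{|x-\xi|_\infty\leq\eps\sqrt r\}$, where
$|\xi|_\infty\leq\sqrt r$. We shall use the following consequence of summation by parts. If $\dv V=0$ on a
cube of side $s$, then
\begin{equation}\label{eq:divcurl}
\big|\text{average of }V\cdot\nabla F\text{ over the cube}\big|\leq Cs^{-1}\max|V|\,\max|F| ,
\end{equation}
with maxima over the cube and its neighbours.

\textbf{Step 1. Reflected solutions.} For functions and vector fields put $F^*(x)=F(-x)$ and
$V_i^*(x)=-V_i(-x-e_i)$. This operation commutes with $\nabla$ and $\dv$. Write $F_y=F(\cdot-y)$. For
$y,k\in\Z^d$ with $|y|_\infty\leq\eps^2\sqrt r$, the function $f'(x)=v(y-x)+k\cdot x$ is a solution with likely
data in every cube under consideration, by (ii) and (iii). With $p=k-2b-My$, this function and its
current are
\[
f'=q+p\cdot x+h^*_y+\text{const},\qquad J'=\nabla q+p+j^*_y .
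\]
Since $x_0$ is generic, the vectors $p$ obtained in this way are $\eps$-dense.

Suppose $|p|\leq CL$. We apply \eqref{eq:mono} to $v$ and $f'$ in the grid cubes of side
$\ell=\lfloor r^{1/4}\rfloor$ contained in the averaging cube, and \eqref{eq:edge} at the remaining vertices.
This gives $\av{(J-J')\cdot\nabla\lceil v-f'\rceil}\geq-\eps$. By \eqref{eq:divcurl}, removing the rounding
costs $O(L/(\eps\sqrt r))$. Hence
\[
\av{(j-p-j_y^*)\cdot(\nabla h-p-\nabla h_y^*)}\geq-2\eps .
\]

\textbf{Step 2. Removing the shift.} Replacing $j_y^*,h^*_y$ by $j^*,h^*$, with $p$ fixed, changes
the left side by $O(L^2\eps)$. There are three terms to check. For $\av{(j-p)\cdot\nabla h^*_y}$, use
\eqref{eq:divcurl} and $|h_y^*-h^*|\leq CL\eps^2\sqrt r$. For $\av{j^*_y\cdot(p+\nabla h^*_y)}$, shift the
averaging cube by $y$, which changes a fraction $O(\eps)$ of its vertices. For $\av{j_y^*\cdot\nabla h}$,
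first shift the cube to get $\av{j^*\cdot\nabla h_{-y}}$, and then use \eqref{eq:divcurl}.

With $V=j-j^*$ and $W=h-h^*$ we have therefore
\[
\av{V\cdot\nabla W}-p\cdot\av{V+\nabla W}+|p|^2\geq-CL^2\eps .
\]
For each $\xi$, choose $p$ within $\eps$ of $\frac12\av{V+\nabla W}$. As $V-\nabla W=\theta-\theta^*$, this yields
\begin{equation}\label{eq:cov}
\tfrac14|\av{\theta-\theta^*}|^2\leq\av{V\cdot\nabla W}-\av V\cdot\av{\nabla W}+CL^2\eps .
\end{equation}

\textbf{Step 3. Averaging over $\xi$.} The operator $\av\cdot$ is symmetric and commutes with $\nabla$.
So the average of the right side of \eqref{eq:cov} over $|\xi|_\infty\leq\sqrt r$ equals
\[
\Big[V\cdot\nabla\big(W-\av{\av W}\big)\Big]+O(L^2\eps).
\]
This is $O(L^2\eps)$ by \eqref{eq:divcurl}, because $|W-\av{\av W}|\leq CL\eps\sqrt r$. By Jensen's
inequality, $|[\theta-\theta^*]|\leq CL\sqrt\eps=C/L$. Finally, $[\theta^*]=-[\theta]+O(r^{-1/2})$ at the centre of
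the reflection.
\end{proof}

\begin{lem}\label{lem:generic}
There is a constant $C_1\geq1$ such that, for $0\leq t_x\leq4\sqrt r$ and $\sqrt r\leq\rho\leq r/4$, the set
$B(x,\rho)\cap B_{r+10d\sqrt r}$ contains at most $L^{C_1}\sqrt r\,\rho^{d-1}$ non-generic vertices.
\end{lem}

\begin{proof}
The ball $B(x,\rho)$ has $O(\sqrt r\rho^{d-1})$ vertices within distance $10d\sqrt r$ of the sphere of radius
$r$. Let $x'$ be one of the other vertices in question, and $M=\partial^2\varphi(x')$. Put
$k_*=\lceil\eps^{-d-1}\rceil$ and $\gamma=k_*^{d+1}/(\eps^2\sqrt r)$.

By the Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}, the discrepancy of a finite
sequence in $\R^d/\Z^d$ is at most $C(1/k_*+\sum_{0<|k|_\infty\leq k_*}|c_k|)$, where the $c_k$ are the Fourier
coefficients of its empirical measure. For the points $My$ with $|y|_\infty\leq\eps^2\sqrt r$, summing
geometric series gives $|c_k|\leq C/(\eps^2\sqrt r\operatorname{dist}(Mk,\Z^d))$. If all these distances are at
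least $\gamma$, the discrepancy is $O(\eps^{d+1})$, and $x'$ is generic. So if $x'$ is not generic, there is
$k\in\Z^d$ with $0<|k|_\infty\leq k_*$ such that
\begin{equation}\label{eq:res}
\operatorname{dist}\big(\partial^2\varphi(\cdot)\,k,\Z^d\big)<2\gamma
\end{equation}
on the whole unit cube around $x'$.

The matrix $I-d\,\hat x\hat x^T$ has eigenvalues $1$ and $1-d$. By \eqref{eq:hess}, as we move along a ray
from $o$ inside $\{r/2\leq|\cdot|\leq2r\}$, the vector $\partial^2\varphi(\cdot)k$ therefore moves on a straight line,
at a speed comparable to $|k|/r$. On a radial segment of length $O(\rho)$ it comes within $2\gamma$ of
$O(1+|k|\rho/r)$ integer points, each time for a length $O(\gamma r/|k|)$. So \eqref{eq:res} holds on a length
$O(\gamma r)$ of the segment. Integrating over the rays and summing over $k$ gives the bound
$Ck_*^d\gamma r\rho^{d-1}$, which has the required form.
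\end{proof}

\begin{lem}\label{lem:large}
If $\sqrt r/2\leq t_x\leq2\sqrt r$, then $|a(x)|\leq C\log\log r$.
\end{lem}

\begin{proof}
Let $\rho_0=L^{C_1}\sqrt r$. In \eqref{eq:a}, the region $|y-x|<\rho_0$ contributes $O(\log L)$, and the region
$|y-x|>r/10$ contributes $O(1)$. By \eqref{eq:K}, the restriction of $K(x,\cdot)$ to the remaining annulus
has total variation $O(1/\rho_0)$. So replacing $\theta$ by $[\theta]$ there costs $O(\sqrt r/\rho_0)$. By Lemma
\ref{lem:average}, the generic vertices now contribute $O(L^{-1}\log r)$. Since $[\theta]$ vanishes outside
$B_{r+10d\sqrt r}$, Lemma \ref{lem:generic} bounds the contribution of the others by a sum of terms
$C\rho_0/\rho$ over dyadic $\rho\geq\rho_0$. This sum is $O(1)$.
\end{proof}

\section{Scales below \texorpdfstring{$\sqrt r$}{the square root of r}}\label{sec:small}

Fix $z\in\R^d$ with $|z|=r$, and let $\nu=z/r$. We assume that $\nu_1=\max_i|\nu_i|$; the other cases
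differ only in notation. For $T\leq\sqrt r$, the sphere is within bounded distance of a hyperplane in
$B(z,T)$. We shall choose this hyperplane to be rational, and compare $v$ with a solution which is
periodic along it.

\subsection{Rational hyperplanes}

For $T\geq1$ and $2\leq i\leq d$, let $p_i/q_i$ be a fraction within distance $1/T$ of $\nu_i/\nu_1$ whose
denominator $q_i\geq1$ is as small as possible. Define
\[
H(T)=T/\max_iq_i\ \in[1,T].
\]
Scales at which $H(T)$ is small are rare, whatever $\nu$ is.

\begin{lem}\label{lem:dioph}
For $H\geq1$, the set $\{T>2H^3:H(T)<H\}$ is covered by $d-1$ intervals of the form $[T_*,HT_*]$.
\end{lem}

\begin{proof}
Suppose that $q_i>T/H$, and let $\alpha=\nu_i/\nu_1$. By Dirichlet's theorem there is a fraction $p/q$ with
$q\leq T/H$ and $|\alpha-p/q|<H/(qT)$. As $q<q_i$, we have $|\alpha-p/q|>1/T$. So $q<H$ and
$|\alpha-p/q|<H/T<1/(2H^2)$. At most one rational number with denominator less than $H$ is within
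$1/(2H^2)$ of $\alpha$. Hence $T_*=|\alpha-p/q|^{-1}$ does not depend on $T$, and $T\in[T_*,HT_*]$.
\end{proof}

For the next two lemmas fix $T\leq\sqrt r$ and $H$ with $L^4\leq H\leq H(T)$. Put
\[
\ell=\lfloor H^{1/2}\rfloor,\qquad s=H^{-1/4}T .
\]
Then $s\geq T^{3/4}$, which is much larger than $\ell$ and $L$. Let $\nu'$ be the unit vector in the direction
$(1,p_2/q_2,\dots,p_d/q_d)$, and let $\tau(x)=(z-x)\cdot\nu'$. We have $\nu'_1\geq c$ and $|\nu-\nu'|\leq C/T$.
Therefore
\begin{equation}\label{eq:flat}
|\tau(x)-t_x|\leq C\qquad\text{on }B(z,T).
\end{equation}

\begin{lem}\label{lem:flat}
Let $|A|\leq L$. There are a rotor configuration and a function $f:\Z^d\to\D$ whose current $J'$ has
divergence $1$ in the slab $S=\{0<\tau<8T\}$, such that $f$ has likely data in every grid $\ell$-cube in $S$,
and $h=f-\tau^2/2-A\tau$ satisfies
\[
|h|\leq C\tau,\qquad|\nabla h|\leq L\qquad\text{on }\{2s\leq\tau\leq4T\}.
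\]
\end{lem}

\begin{proof}
Repeat the restriction of $\omega$ to $\{0,\dots,\ell-1\}^d$ periodically. Let $\Lambda\subset\ell\Z^d$ be the
lattice generated by the vectors $\ell(q_ie_i-p_ie_1)$, $2\leq i\leq d$. These are orthogonal to $\nu'$ and
have length $O(H^{-1/4}s)$. The quotient $\Z^d/\Lambda$ consists of $N=\prod_i\ell q_i$ lines in direction
$e_1$, so $S/\Lambda$ is finite.

\textbf{Step 1. Existence.} Put $P=\tau^2/2+A\tau$, so that $\Delta P=1$. Put also
$\Pi=(\tau+1)(8T+1-\tau)$, so that $\Delta\Pi=-2$. Consider the $\Lambda$-periodic functions $f$ which equal
$\lfloor P\rfloor$ outside $S$ and satisfy $\dv J'\leq1$ in $S$. There is at least one, given on $S$ by
$\lfloor P+C\Pi\rfloor$. They are uniformly bounded below by the minimum principle, since $\Delta f\leq1+4d$ in
$S$. Choose one which minimizes $\sum_{S/\Lambda}f$. Lowering $f$ by $1/(2d)$ on an orbit $x+\Lambda$ raises the
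integer $\dv J'$ by one on this orbit, and raises it nowhere else. By minimality, $\dv J'=1$ in $S$.

Thus $\Delta h=-\dv\theta'$ in $S$, where $\theta'=J'-\nabla f$, and $|h|\leq1$ outside $S$. Lemma
\ref{lem:linear}(a) and the maximum principle give $|h|\leq C(t+\Pi/t)$ in $S$, for every $t\geq1$. Hence
\begin{equation}\label{eq:crude}
|h|\leq C\sqrt\Pi\qquad\text{in }S.
\end{equation}
In particular $|f|\leq r^3$ in $S$. Since $\omega$ is typical, $f$ has likely data in the grid cubes in $S$.

\textbf{Step 2. Oscillation in a layer.} By \eqref{eq:crude} and Lemma \ref{lem:linear}(b) with radius
$\tau/10$,
\[
|\nabla h|\leq C\big((T/s)^{1/2}+\log r\big)\leq CH^{1/4}\qquad\text{on }\{s/2\leq\tau\leq7T\}.
\]
Let $s\leq\tau_0\leq6T$. Modulo $\Lambda$, any two vertices of the layer $\{|\tau-\tau_0|<1\}$ are at distance
$O(H^{-1/4}s)$. So $h$ varies by at most $Cs$ in this layer.

\textbf{Step 3. Average over a layer.} Let $\zeta$ be the function of $\tau$ which vanishes outside $(0,8T)$,
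equals $\tau_0$ at $\tau=\tau_0$, and is linear in between. Summing by parts on $\Z^d/\Lambda$,
\[
\sum h\,\Delta\zeta=\sum\zeta\,\Delta h=\sum\nabla\zeta\cdot\theta'=O(N\tau_0).
\]
The function $\Delta\zeta$ is bounded, and vanishes unless $\tau$ is within $1$ of $0$, $\tau_0$ or $8T$. By
\eqref{eq:crude}, the two outer layers contribute $O(N\sqrt T)$ to the left side. In the middle layer all
second differences of $\zeta$ are non-positive, and those in direction $e_1$ add up to at most $-\nu_1'$ on
each of the $N$ lines. So a weighted average of $h$ over this layer is $O(\tau_0+\sqrt T)=O(\tau_0)$.

Together with Step 2, this gives $|h|\leq C\tau$ on $\{s\leq\tau\leq6T\}$. A second application of Lemma
\ref{lem:linear}(b) gives $|\nabla h|\leq C\log r$ on $\{2s\leq\tau\leq4T\}$.
\end{proof}

\subsection{The iteration step}

Define
\[
X(A,T)=\{x\in B(z,T):\ t_x\geq L,\ a(x)>A\},\qquad m(A,T)=T^{-d}\,|X(A,T)| .
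\]
Raising the level $A$ by a constant improves the density $m$ by a power.

\begin{lem}\label{lem:step}
There are constants $c_2,C_2>0$ such that, for $|A|\leq L/2$ and $T'\leq c_2T$,
\[
m(A+C_2,T')\leq(T/T')^d\,L^4\,\big(m(A,T)^{1+1/d}+H^{-1/4}\big).
\]
The same holds with $-a$ in place of $a$.
\end{lem}

\begin{proof}
Write $m=m(A,T)$. Take $f$ and $J'$ from Lemma \ref{lem:flat}, with a parameter $A'$ to be chosen.
Let $U=\{x\in B(z,T):t_x\geq3s\}$. By \eqref{eq:flat} and $T\leq\sqrt r$, we have $\varphi-\tau^2/2=O(t_x)$ and
$\nabla(\varphi-\tau^2/2)=O(1)$ on $U$. Hence, on $U$,
\begin{equation}\label{eq:diff}
|v-f-(a-A')t_x|\leq C_3t_x,\qquad|\nabla(v-f)|+|J-J'|\leq CL,
\end{equation}
with $C_3$ independent of $A'$. By \eqref{eq:osc}, there is a constant $C_4$ with $|a-a(x)|\leq C_4$ on
$B(x,t_x/2)$ for all $x\in U$. We choose $A'=A+C_3+C_4$ and $k=\lceil10Ls\rceil$, and set
\[
Z=\max\big(\lceil v-f-k\rceil,0\big)\ \text{ on }U,\qquad Z=0\ \text{ on }B(z,T)\setminus U .
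\]
Since $|v-f|\leq2Lt_x$ on $U$, the function $Z$ vanishes at all depths up to $5s$.

\textbf{Step 1. Size of $Z$.} Let $x\in B(z,T/2)$ with $Z(x)>0$. Then $a(x)>A+C_4$, and so
$B(x,t_x/2)\subset X(A,T)$. It follows that $t_x\leq Cm^{1/d}T$ and $Z(x)\leq CLm^{1/d}T$. Therefore
\[
\sum_{B(z,T/2)}Z\leq CL\,m^{1+1/d}\,T^{d+1}.
\]

\textbf{Step 2. Energy estimate.} Let $0\leq\chi\leq1$ be equal to $1$ on $B(z,T/4)$ and to $0$ outside
$B(z,T/3)$, with $|\nabla\chi|\leq C/T$. Since $\dv(J-J')=0$ on the support of $\chi Z$,
\[
\sum_x\chi\,(J-J')\cdot\nabla Z=-\sum_{x,i}Z(x+e_i)\,\nabla_i\chi(x)\,(J_i-J'_i)(x)\leq CL^2m^{1+1/d}T^d .
\]
On each grid $\ell$-cube $Q$, replace $\chi$ by one of its values $\chi_Q$. This changes the left side by
$O(L^2\ell T^{d-1})$, and turns it into $\sum_Q\chi_QI_Q$.

If $\chi_Q\neq0$, then either $\nabla Z=0$ on $Q$, or $Q$ and its neighbours lie in $U$. In the second case
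Lemma \ref{lem:mono} applies to $v$ and $f+k$. So \eqref{eq:mono} holds in both cases. Call $Q$
\emph{steep} if
\[
\sum_{x\in Q}\sum_i|\nabla_iZ(x)|\geq10d\,\ell^d .
\]
A steep cube has $I_Q\geq\ell^d$, by \eqref{eq:edge}. Hence the union $\Omega$ of the steep cubes which meet
$B(z,T/5)$ satisfies
\begin{equation}\label{eq:steep}
|\Omega|\leq C\Big(L^2m^{1+1/d}+\frac{L^2\ell}T+\Big(\frac L\ell\Big)^{1/2}\Big)T^d
\leq CL^2\big(m^{1+1/d}+H^{-1/4}\big)T^d .
\end{equation}

\textbf{Step 3. Covering.} Let $x\in X(A+C_2,c_2T)$ with $t_x\geq k$. By \eqref{eq:diff}, we have
$Z\geq(C_2-C)t_x/2$ on $B(x,t_x/2)$. At least $ct_x^{d-1}$ lattice lines in direction $e_1$ meet this ball.
Along each of them the depth decreases at a rate at least $c$. So each reaches a zero of $Z$ inside
$B(x,C_5t_x)$, for a constant $C_5$. Choose $c_2$ so small that this larger ball lies in $B(z,T/5)$. Then
\[
\sum_{B(x,C_5t_x)}|\nabla_1Z|\geq c\,(C_2-C)\,t_x^d .
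\]
The cubes which are not steep contribute at most $Ct_x^d$ to this sum. None of the constants $c,C$ here
depends on $C_2$. So for large $C_2$ the steep cubes contribute at least $t_x^d$. As $|\nabla Z|\leq CL$,
\[
|\Omega\cap B(x,C_5t_x)|\geq t_x^d/(CL).
\]
By the Vitali covering lemma, there are at most $CL|\Omega|$ such vertices $x$. The number of vertices of
$B(z,T)$ with $0\leq t_x<k$ is at most $CkT^{d-1}\leq CLH^{-1/4}T^d$. With \eqref{eq:steep}, this proves the
inequality.

For $-a$, use the parameter $-A'$ in Lemma \ref{lem:flat} and exchange the roles of $v$ and $f$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:random}(a)}

We pass to logarithmic scales $\eta=\log T$. Put $\eta_1=\frac12\log r$ and $\lambda_0=C_*\log L$, where $C_*$
is a large constant. Let $\bar a(\eta)$ be the value of $a$ at a vertex closest to $z-\e^\eta\nu$.

\begin{lem}\label{lem:small}
We have $|\bar a(\lambda_0)-\bar a(\eta_1)|\leq C\log\log r$.
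\end{lem}

\begin{proof}
For $0\leq\eta\leq\eta_1$ define
\[
\lambda(\eta)=\min\Big\{\eta_1-\eta,\ \inf_{\eta'\geq0}\big(\log H(\e^{\eta'})+|\eta-\eta'|\big)\Big\}.
\]
This function is $1$-Lipschitz, and $\lambda(\eta)\leq\log H(\e^\eta)\leq\eta$. By Lemma \ref{lem:dioph}, for every
$b\geq1$,
\begin{equation}\label{eq:cover}
\{\lambda<b\}\text{ is covered by $d+1$ intervals of length $5b$.}
\end{equation}
The closed set $\{\lambda\leq\lambda_0\}$ contains $\lambda_0$ and $\eta_1$. By \eqref{eq:cover}, we can cut
$[\lambda_0,\eta_1]$ at points of this set into at most $2d+1$ intervals, each of which either has length
$O(\lambda_0)$ or has $\lambda>\lambda_0$ in its interior. Across an interval of the first kind, $\bar a$ changes by
$O(\lambda_0)$, by \eqref{eq:osc}. Let $[\eta_-,\eta_+]$ be of the second kind, so that $\lambda(\eta_\pm)=\lambda_0$.
It is enough to show
\begin{equation}\label{eq:gap}
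\bar a(\eta_-)\leq\bar a(\eta_+)+C\log\log r,
\end{equation}
since the same argument applies to $-a$.

We propagate the inequality
\begin{equation}\label{eq:inv}
m(A,\e^\eta)\leq\e^{-\lambda(\eta)/8}.
\end{equation}
It holds for $\eta=\eta_+$ and $A=\bar a(\eta_+)+C\lambda_0$, because by \eqref{eq:osc} all vertices of
$X(A,\e^\eta)$ then have depth at most $c\,\e^{\eta-\lambda_0/8}$.

Suppose that \eqref{eq:inv} holds for some $\eta\in[\eta_-,\eta_+]$ and $|A|\leq L/2$. Write $\lambda=\lambda(\eta)$,
so that $\lambda\geq\lambda_0$. Put $\kappa=1/(32d^2)$ and $\eta'=\eta-\kappa\lambda$. If $C_*$ is large, Lemma \ref{lem:step}
with $T=\e^\eta$ and $H=\e^\lambda$ gives
\[
m(A+C_2,\e^{\eta'})\leq2L^4\,\e^{d\kappa\lambda-(1+1/d)\lambda/8}\leq\e^{-(1+\kappa)\lambda/8}\leq\e^{-\lambda(\eta')/8}.
\]
So \eqref{eq:inv} holds for $(A+C_2,\eta')$. We repeat this step until $\eta<\eta_-$ for the first time.

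A step with $\lambda\in[b,2b)$ has length at least $\kappa b$. By \eqref{eq:cover}, there are $O(1)$ such steps
for each $b$. Since $\lambda_0\leq\lambda\leq\log r$, the total number of steps is $O(\log\log r)$. In particular
$|A|\leq C\log r\leq L/2$ throughout.

The final value of $\eta$ lies in $[\eta_--\kappa\lambda_0,\eta_-)$, by the Lipschitz property, and
$\lambda(\eta)\geq\lambda_0/2$ there. So \eqref{eq:inv} shows that some vertex of $B(z,\e^\eta)$ with depth at least
$\e^\eta/2$ has $a\leq A$. By \eqref{eq:osc}, $\bar a(\eta_-)\leq A+C\lambda_0$. This proves \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}(a)]
By Lemma \ref{lem:typical} we may assume that $\omega$ is typical. Lemmas \ref{lem:large} and
\ref{lem:small} give $|\bar a(\lambda_0)|\leq C\log\log r$, uniformly in $z$. Let $t=\e^{\lambda_0}=L^{C_*}$. By
\eqref{eq:osc}, $|a|\leq C\log\log r$ at all depths between $t/2$ and $2t$. Since $\log t=O(\log\log r)$,
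Lemma \ref{lem:reduce} completes the proof.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Fix an ordering $\cc$ of the $2d$ directions. We show that a suitable choice of initial rotors in a
ball of radius $\ell$ forces a fluctuation of order $\log\ell$, whatever the rotors are elsewhere.

Let $P_j=\cc(1)+\dots+\cc(j)$, with $j$ taken modulo $2d$. Each coordinate of $P_j$ goes up once and down
once per period, so the $P_j$ are corners of one unit cube. Some corner is visited exactly once. To see
this, take a shortest non-empty cyclic block $\cc(j_0),\dots,\cc(j_0+k)$ with sum zero. It contains
$-\cc(j_0)$. A block of fewer than $2d$ terms which starts with $\cc(j_0+1)$ and has sum zero would be at
least as long. It would thus contain $-\cc(j_0)$ but not $\cc(j_0)$, which is impossible. Hence
$P_j\neq P_{j_0}$ for all $j\not\equiv j_0$.

Let $\Sigma$ be a closed spherical cap of positive area inside the open orthant which points from the
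centre of the cube towards $P_{j_0}$. For $\nu\in\Sigma$ we then have
\begin{equation}\label{eq:cap}
\nu\cdot(P_{j_0}-P_j)\geq c\quad(j\not\equiv j_0),\qquad c\leq\nu_1^2\leq1-c .
\end{equation}

\begin{lem}\label{lem:pattern}
Let $z\in\R^d$ with $\nu=z/|z|\in\Sigma$, and let $C\leq\ell\leq|z|^{1/4}$. One can assign cyclic shifts of $\cc$
to the vertices of $B(z,\ell)$ so that $\delta_n\geq c\log\ell$, for every rotor configuration which extends
this assignment and every $n$ with $\big|r-|z|\big|\leq1$.
\end{lem}

\begin{proof}
Let $s=\sqrt\ell$, and let $\xi$ and $\xi'$ be vertices closest to $z+s\nu$ and $z+\ell\nu$. Define
\[
\Phi_\xi(x)=\nu\cdot\partial\Gamma(x-\xi),\qquad
h_\xi(x)=\tfrac12\sum_i\nu_i\big(g(x-\xi+e_i)-g(x-\xi-e_i)\big),
\]
and likewise for $\xi'$. By \eqref{eq:fine}, $h_\xi=\Phi_\xi+O(|x-\xi|^{-d-1})$.

For $x\in B(z,\ell)\setminus\{\xi\}$, let $j(x)$ minimize $\partial\Phi_\xi(x)\cdot P_j$, and put
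$\omega_x(i)=\cc(j(x)+i)$. At $\xi$ take any shift. The sum of all steps made from $x$ is then
\[
S_x=P_{j(x)+u(x)}-P_{j(x)},\qquad\text{and}\qquad\partial\Phi_\xi(x)\cdot S_x\geq0 .
\]
We may assume that $\delta_n\leq\log\ell$. We shall estimate
\[
\mathbf W=\sum_{x\in R_n\cap B(z,\ell)}\partial\Phi_\xi(x)\cdot S_x
\]
from both sides.

\textbf{Step 1. $\mathbf W\leq C(1+\delta_n)$.} If $|x|\leq r+s/2$, then $|x-\xi|\asymp s+|x-z|$. If moreover
$|x|\geq r-s/2$, then $|\nu\cdot(x-\xi)|\leq C(s+|x-z|^2/r)$. So the integral of $|\Phi_\xi|$ over each sphere
$|x|=\rho$ with $|\rho-r|\leq s/2$ is bounded. By the mean value property, $n\Phi_\xi(o)=\int_{B_r}\Phi_\xi$.
Errors of order $|x-\xi|^{-d-1}$ are summable, and therefore
\[
\sum_{x\in R_n}h_\xi(x)-nh_\xi(o)=\int\big(\one_{R_n^\Box}-\one_{B_r}\big)\Phi_\xi+O(1)=O(1+\delta_n).
\]
The same holds for $\xi'$, and hence for $h=h_\xi-h_{\xi'}$.

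On the other hand, adding up the increments of $h$ along all steps of all particles gives the rotor
weight identity of \cite{HP},
\[
\sum_{x\in R_n}h(x)-nh(o)=\sum_{x\in R_n}\sum_{i=1}^{u(x)}\big(h(x+\omega_x(i))-h(x)\big).
\]
Since $h_\xi$ and $h_{\xi'}$ are harmonic on $R_n$, full turns contribute nothing, and we may reduce $u(x)$
modulo $2d$. Outside $B(z,\ell)$, the increments of $h$ are $O(\ell|x-z|^{-d-1})$ and contribute $O(1)$.
Inside $B(z,\ell)$, the increments of $h_{\xi'}$ are $O(\ell^{-d})$ and contribute $O(1)$, while those of $h_\xi$
contribute $\mathbf W+O(1)$. This proves the claim.

\textbf{Step 2. Many rotors do not make only full turns.} With $\vartheta=(x-\xi)/|x-\xi|$ we have
\[
\partial\Phi_\xi(x)=\frac{\nu-d(\nu\cdot\vartheta)\vartheta}{d\beta\,|x-\xi|^d},
\]
which is a negative multiple of $\nu$ for $\vartheta=-\nu$. By \eqref{eq:cap} there is a small constant $c_0$ such
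that, whenever $|\vartheta+\nu|\leq2c_0$, we have $j(x)=j_0$ and
\begin{equation}\label{eq:gain}
\partial\Phi_\xi(x)\cdot S_x\geq c\,|x-\xi|^{-d}\qquad\text{if }v(x)\notin\Z .
\end{equation}
Let $\mathcal C$ be the set of vertices with $|\vartheta+\nu|\leq c_0$ and $10s\leq|x-\xi|\leq\ell/2$. They all have
depth at least $s$. We claim that there is a constant $k$ such that, for every $x\in\mathcal C$, the function
$v$ takes a non-integer value in $B(x,k+1)$.

Suppose not. Then $\theta=0$ on $B(x,k)$, and the second difference
\[
\Delta_1v(x)=v(x+e_1)-2v(x)+v(x-e_1)
\]
is an integer. By \eqref{eq:fine}, third differences of $g$ are $O(|y|^{-d-1})$, and so is
$\Delta_1g-\partial_1^2\Gamma$. From \eqref{eq:rep} we get
\[
\Delta_1v(x)=\sum_{y\in R_n}\Delta_1g(x-y)-n\Delta_1g(x)+O(1/k).
\]
We compare this with $\partial_1^2\varphi(x)$, where $\varphi=\Gamma*\one_{B_r}-n\Gamma$ near $x$. A cube centred at $x$,
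with odd side length comparable to $t_x$ and contained in $R_n^\Box\cap B_r$, contributes exactly $1/d$ to both
expressions, by symmetry between the coordinates. Outside this cube, replacing the sum by an integral
costs $O(1/t_x)$, and replacing $R_n^\Box$ by $B_r$ costs $O((1+\delta_n)/t_x)$. The source terms differ by
$O(1/r)$. With \eqref{eq:hess},
\[
\Delta_1v(x)=\nu_1^2+O\Big(\frac1k+\frac{\log\ell}{\sqrt\ell}+\frac\ell r\Big).
\]
By \eqref{eq:cap}, this is not an integer if $k$ and $\ell$ are large. The claim follows.

All terms of $\mathbf W$ are non-negative. So the claim and \eqref{eq:gain} give
\[
\mathbf W\geq c\sum_{x\in\mathcal C}|x-\xi|^{-d}\geq c\log\ell .
\]
Together with Step 1, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:worst}]
For all large integers $m$, choose successively points $z_m\in m\Sigma$ so that the balls $B(z_m,m^{1/4})$
are disjoint. This is possible, since at most $2m^{1/4}$ earlier balls restrict the choice of $z_m$, and
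each of them excludes an area $O(m^{(d-1)/4})$ from a cap of area $cm^{d-1}$. Place the rotors of Lemma
\ref{lem:pattern} in these balls, and arbitrary rotors elsewhere. The lemma with $m=\lfloor r\rfloor$ gives
$\delta_n\geq c\log r$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}(b)]
Let $\mu$ give positive mass to all cyclic shifts of $\cc$. For a large integer $m$, put
$\ell=(\log m)^{1/(2d)}$, and choose $\lceil m^{3/4}\rceil$ disjoint balls of radius $\ell$ with centres in $m\Sigma$.
Each has $O(\sqrt{\log m})$ vertices. So for large $m$ each carries the rotors of Lemma \ref{lem:pattern}
with probability at least $m^{-1/4}$, independently of the others. The probability that none of them does
is at most $\exp(-\sqrt m)$. By the Borel--Cantelli lemma, almost surely one of them does for every large
$m$. Taking $m=\lfloor r\rfloor$, we obtain $\delta_n\geq c\log\ell\geq c\log\log r$ for all large $n$.
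\end{proof}

\end{document}
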